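\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf R}\newcommand{\N}{\mathbf N}\newcommand{\T}{\mathbf T}
\newcommand{\LL}{\mathscr L}\newcommand{\Pp}{\mathsf P}\newcommand{\Pt}{\widetilde{\mathsf P}}
\newcommand{\I}{\mathcal I}\newcommand{\D}{\mathcal D}\newcommand{\RR}{\mathcal R}
\newcommand{\V}{\mathcal V}\newcommand{\W}{\mathcal W}\newcommand{\E}{\mathcal E}
\newcommand{\A}{\mathcal A}\newcommand{\G}{\mathcal G}\newcommand{\NN}{\mathcal N}
\newcommand{\bF}{\mathbf F}\newcommand{\jj}{\mathbf j}\newcommand{\one}{\mathbf 1}
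\newcommand{\UU}{\mathbb U}\newcommand{\FF}{\mathbb F}\newcommand{\Tb}{\bar{\mathcal T}}
\newcommand{\eps}{\varepsilon}

\title{The paracontrolled ansatz for singular SPDEs\\ with critical initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bruned and Moench solved general subcritical singular SPDEs by a paracontrolled ansatz, for regular initial data. We extend their theorem to systems and to scaling-critical initial data. We obtain existence, unconditional uniqueness, continuity, and an expansion of arbitrary order. This covers all continuous data for generalised KPZ systems and all data in $L^d$ for the $\Phi^4$ equation on $\T^d$, $d\ge2$, both in the full subcritical regime. The main tool is a transfer theorem: a linearly stable solution of the noise-free equation, even a large one that is singular at time zero, determines a unique solution of the SPDE. We also prove that, for systems, continuous data cannot be replaced by bounded data.
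\end{abstract}

\tableofcontents

\section{Introduction}

Regularity structures give a local solution theory for subcritical singular SPDEs \cite{Hai14,BHZ,CH,BCCH}. Paracontrolled calculus \cite{GIP} describes the same solutions through paraproducts. Bruned and Moench \cite{BM} have extended this description to the general equation
\begin{equation}\label{spde}
\LL u=\sum_{\ell}F_\ell(u,\partial u,\dots)\,\xi_\ell ,\qquad (t,x)\in\R_+\times\T^d,
\end{equation}
where $\LL=\partial_t-L$ is parabolic of order $\beta$. Their main theorem produces a unique local solution
\[
u=\sum_{|\I\tau|<\gamma_0}\Pp(u_\tau,Z_{\I\tau})+u^\#,
\]
continuous in the data, when the initial condition lies in $C^{\gamma_0}$. The exponent $\gamma_0$ exceeds the order of every derivative on the right of \eqref{spde}. It is larger than $3/2$ for the multiplicative stochastic heat equation. The purpose of this paper is to lower the regularity of the initial condition to the limit set by scaling.

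We let $u$ take values in $\R^N$ and suppress component indices. As in \cite{BCCH,BM}, one first subtracts the explicit part $u^-$ of the solution that is not function-valued. It is zero when $u$ has positive regularity. The initial condition is imposed on $v=u-u^-$, which solves
\begin{equation}\label{red}
\LL v=r+\sum_{j\in J}f_j(v,\partial v,\dots)\prod_{i=1}^{n_j}\partial^{k_{j,i}}v\;\Theta_j .
\end{equation}
Here $J$ is finite and $r$ is smooth. Each $\Theta_j$ is either $\one$ or an explicit stochastic object of degree $|\Theta_j|\in(-\beta,0)$. The smooth functions $f_j$ depend on derivatives of order at most $\mathsf m$, with $\mathsf m=-\infty$ if they are all constant. The power gained by the $j$-th term at regularity $\eta$ is
\[
e_j(\eta)=\beta+|\Theta_j|-\eta-\sum_{i=1}^{n_j}\big(|k_{j,i}|-\eta\big)_+ .
\]
Subcriticality takes the following form: there is a non-integer $\alpha$ such that
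\begin{equation}\label{sub}
\max(\mathsf m,0)<\alpha<\beta,\qquad e_j(\alpha)>0\quad\text{for all }j .
\end{equation}
We call $\eta\in[\mathsf m,\alpha)$ \emph{admissible} if $e_j(\eta)\ge0$ for all $j$, with equality only for terms with $\Theta_j=\one$. The terms with $e_j(\eta)=0$ are called \emph{critical}. We write $J_0$ for their index set and $F_0$ for their sum. The space of initial data is
\[
\E^\eta=\begin{cases}\text{the closure of $C^\infty(\T^d)$ in }C^\eta(\T^d),&\eta\ge0,\\ L^{d/|\eta|}(\T^d),&-d\le\eta<0.\end{cases}
\]
For integer $\eta\ge 0$ this is the classical space $C^\eta$. Throughout, $\gamma>\beta$ is a fixed exponent that may be as large as one wishes. Models and solutions are defined in Section~\ref{sec:not}.

\begin{theorem}\label{main}
Let $\eta\ge-d$ be admissible, with $J_0=\emptyset$ if $\eta=-d$. For every model and every $u_0\in\E^\eta$ there is $T>0$ such that the following holds.
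\begin{enumerate}
\item[(i)] Equation \eqref{red} has exactly one solution on $(0,T)$ such that $v(t)\to u_0$ in $\E^\eta$ as $t\to0$.
\item[(ii)] For $0<s<T/2$, on $[s,T)\times\T^d$,
\begin{equation}\label{ansatz}
u=u^-+\sum_{0<|\I\tau|<\gamma}\Pp\big(1_{t>s/2}\,u_\tau,\,Z_{\I\tau}\big)+u^\#_s,\qquad u^\#_s\in C^\gamma .
\end{equation}
The functions $Z_{\I\tau}\in C^{|\I\tau|}$ depend only on the model, and $u_\tau=\Upsilon_F[\tau](\partial_*u)/S(\tau)$ are the elementary differentials.
\item[(iii)] If $u_0^n\to u_0$ in $\E^\eta$ and the models converge, then the solutions $v^n$ exist on $(0,T)$ for large $n$. For all $T'<T$ and $\gamma'<\gamma$, they converge to $v$ in $C([0,T'];\E^\eta)$, and the remainders $u_s^\#$ converge in $C^{\gamma'}([s,T']\times\T^d)$.
\item[(iv)] If the model is built from smooth noises and a preparation map $R$, then $u$ solves the renormalised equation $\LL u=\sum_\ell\Upsilon_F[R^*\Xi_\ell](u,\partial u,\dots)\,\xi_\ell$ for $t>0$.
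\end{enumerate}
\end{theorem}

Whenever the BPHZ models converge \cite{CH,HS}, parts (iii) and (iv) give convergence of the renormalised solutions for these data.

There is always an admissible $\eta<\gamma_0$. Indeed, if $\gamma_0\ge\alpha$, take $\eta$ just below $\alpha$. Otherwise take $\eta$ between $\gamma_0$ and the highest order of a derivative in \eqref{spde}. So Theorem~\ref{main} covers all the data of \cite{BM}. It also goes beyond the general theory of \cite{Hai14,BCCH}. That theory takes H\"older data, and needs every term to be strictly subcritical and integrable at $t=0$. In our notation this means $e_j(\eta)>\max(0,-\eta)$.

Critical data have been reached for particular equations. Hairer and Rosati \cite{HR} treat $L^2$ data for the two-dimensional stochastic Navier--Stokes equations by energy estimates, and expect this to extend to a broader class of equations. The closest work to ours is that of Sauer and Steele \cite{SS}. They start the generalised KPZ equation from $L^\infty$ data, by expanding around a deterministic profile and removing the critical terms with an integrating factor. In another direction, Hairer and Labb\'e \cite{HL} allow Dirac data for linear multiplicative equations.

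Like \cite{SS}, we expand around a deterministic profile. Our second theorem shows that no algebraic structure of the nonlinearity is needed for this: linear stability of the profile is enough. Set $\rho=t^{1/\beta}$ and $O_T=(0,T)\times\T^d$.

\begin{definition}\label{profile}
Let $\eta$ be admissible and $0<\theta<\min_{j\notin J_0}e_j(\eta)$. A smooth solution $\bar u$ of $\LL\bar u=F_0(\bar u)$ on $O_{T_0}$ is a \emph{stable profile}, with weight $m>0$ and constant $M$, if the following holds with $\omega=\rho^\theta m$.
\begin{enumerate}
\item[(P1)] One has $M^{-1}\le m(z')/m(z)\le M$ whenever $|z-z'|\le\rho(z)/2$. Moreover $M^{-1}\rho^{\alpha-\theta}\le m\le M\rho^\eta$, and $m=\rho^\eta$ if $\eta\ge0$.
\item[(P2)] For $|k|\le2\gamma$ one has $|\partial^k\bar u|\le Mb_k$, where $b_k=1$ if $|k|\le\eta$ and $b_k=m\rho^{-|k|}$ otherwise.
\item[(P3)] Let $A=DF_0(\bar u)$. For every $T\le T_0$ and every continuous $g$ on $O_T$ with $|g|\le\rho^{-\beta}\omega$, the equation $\LL w=Aw+g$ has exactly one solution on $O_T$ with $w/\omega$ bounded. This solution satisfies $|w|\le M\omega$.
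\end{enumerate}
\end{definition}

No smallness is assumed, and the definition involves only the degrees of the noises. The space $\D^\gamma_\omega$ in the next statement is defined in \eqref{norm}, and $\jj$ denotes the Taylor lift.

\begin{theorem}\label{transfer}
Let $\bar u$ be a stable profile. For every model there is a solution $V$ of \eqref{red} on some $O_T$ with $\|V-\jj\bar u\|_{\gamma,\omega}\le1$. In particular $|v-\bar u|\le\omega$. Once the equation and the exponents are fixed, $T$ depends only on $T_0$, $M$ and a bound on the model. Furthermore:
\begin{enumerate}
\item[(i)] Every solution $V'$ such that $V'-\jj\bar u\in\D^\gamma_\omega$ near $t=0$ coincides with $V$.
\item[(ii)] Let $\bar u^n$ be stable profiles with the same $\theta,T_0,M$ and with weights $m^n$. If $\bar u^n\to\bar u$ locally uniformly, $m^n\to m$ pointwise, and the models converge weakly, then $V^n\to V$ locally uniformly on $O_T$.
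\item[(iii)] The expansion \eqref{ansatz} holds, with $\|u_s^\#-\bar u\|_{C^\gamma([s,T)\times\T^d)}\lesssim s^{(\eta+\theta-\gamma)/\beta}$.
\end{enumerate}
\end{theorem}

In view of \cite{SS}, one may hope to replace $\E^0=C^0$ by $L^\infty$ in Theorem~\ref{main}. Our last result shows that this fails for systems, whatever the noise. We identify $\R^2$ with $\mathbf C$.

\begin{theorem}\label{nonunique}
Let $d=1$ and $|\Xi|>-2$. Let $g,\sigma:\mathbf C\to\mathbf C$ be smooth, with $g(u)=1/u$ for $|u|\ge1/2$. For every model, the system
\begin{equation}\label{cex}
\partial_tu=\partial_x^2u-g(u)(\partial_xu)^2+\sigma(u)\xi
\end{equation}
has two distinct bounded solutions on some $(0,T)$ that converge to the same step function $u_0$ as $t\to0$, in every $L^p$ with $p<\infty$. Each of them is a locally uniform limit of solutions whose initial data are smooth, have modulus one, and converge to $u_0$ in these $L^p$.
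\end{theorem}

The proofs rest on four ideas.
\begin{itemize}
\item We measure the perturbation against a weight $m(t,x)$ that records where the datum is large. Terms that are not integrable in time in the supremum norm become integrable against this weight. This is what gives Lebesgue data.
\item The linearisation $A$ of the critical terms gains no power of $t$, so it cannot in general be treated as a perturbation. After integration, however, it raises the degree of every non-polynomial tree by at least one. Finitely many iterations of a local parametrix therefore reduce the linear problem, for any model, to the classical problem (P3).
\item Profiles with critical data are built by adapting the deterministic methods of Weissler and Kato \cite{Wei,Kato} for $\eta<0$, and of Koch, Tataru and Lamm \cite{KT,KL} for $\eta=0$.
\item Unconditional uniqueness follows by restarting at a time $s$ and letting $s\to0$, as Brezis and Cazenave do in \cite{BC}.
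\end{itemize}

\begin{remark}
The spaces in Theorem~\ref{main} are sharp for the class of equations in the following sense. For $\partial_tu=\Delta u+u^3$ with $d\ge2$, the theorem gives $L^d$, and well-posedness fails in $L^p$ for $p<d$; see \cite{Wei}. Nor can $L^d$ be replaced by $C^{-1}$, since there is norm inflation in $C^\eta$ for $\eta\le-2/3$ \cite{COW}. Theorem~\ref{nonunique} deals with $\eta=0$. We do not claim optimality for each individual equation, and we do not treat the case where a term containing a noise is exactly critical.
\end{remark}

\begin{remark}
Our statement and method differ from those of \cite{BM} in three ways. The fixed point is solved for modelled distributions, and the ansatz is derived afterwards. Continuity is expressed in terms of the model, which is parametrised by the paracontrolled data \cite{BH}. Finally, the coefficients in \eqref{ansatz} are cut off near $t=0$, because for rough data they need not be integrable there.
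\end{remark}

Two examples show the gain. Consider first the generalised KPZ system
\[
\partial_tu=\Delta u+\Gamma(u)(\nabla u,\nabla u)+h(u)\nabla u+h_0(u)+\sigma(u)\xi,\qquad |\Xi|=-2+\delta .
\]
At $\eta=0$ the quadratic term is critical and the noise term has $e_j=\delta$. Theorem~\ref{main} thus applies to all continuous data, for every $\delta>0$ and arbitrary smooth coefficients.

Consider next $\partial_tu=\Delta u-u^3+\xi$ with $|\Xi|=-3+\delta$, $0<\delta<1$ and $d\ge2$. The terms of \eqref{red} that depend on $v$ are $v^3$, $v^2\Theta$ with $|\Theta|\ge-1+\delta$, and $v\Theta$ with $|\Theta|\ge-2+2\delta$. At $\eta=-1$ the first is critical and the others have $e_j\ge\delta$. We obtain all data in $L^d$, for every $\delta$. The H\"older theory requires $\eta>-2/3$ and $\eta>-2\delta$. Through the embedding $L^p\subset C^{-d/p}$ it reaches at best $p>\max(3d/2,d/2\delta)$, which diverges as $\delta\to0$.

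Section~\ref{sec:not} fixes the setting and states the results we quote. Section~\ref{sec:ansatz} derives the ansatz for weighted modelled distributions. Section~\ref{sec:lin} solves the linearised equation, and Section~\ref{sec:fix} proves Theorem~\ref{transfer}. Section~\ref{sec:crit} constructs profiles with critical data and proves Theorem~\ref{main}. Section~\ref{sec:ex} proves Theorem~\ref{nonunique} and gives further examples.

\section{Notations and prerequisites}\label{sec:not}

\subsection{Analytical setting}

The operator $L$ has real constant coefficients and is homogeneous of even order $\beta$. Its symbol is $-a(\xi)$, with $a(\xi)\simeq|\xi|^\beta$. We put $|(t,x)|=|t|^{1/\beta}+|x|$ and $|k|=\beta k_0+k_1+\dots+k_d$. Balls and H\"older spaces in space-time refer to this scaling. All time horizons are at most $1/2$.

Let $P_t=e^{tL}$, with kernel $p_t$, and let $Gg(t)=\int_0^tP_{t-s}g(s)\,ds$. Let $Q_\lambda(x)=c_d\lambda^{-d}(1+|x/\lambda|^2)^{-(d+1)/2}$ be the Poisson kernel. Then $|\partial^kp_t|\lesssim\rho^{-|k|}Q_\rho$ and $Q_\lambda*Q_\mu=Q_{\lambda+\mu}$.

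A \emph{weight} is a positive measurable function on $O_T$ that satisfies the first condition in (P1) for some constant. We call a weight $m$ \emph{excessive} if $Q_{(t-s)^{1/\beta}}*m(s)\lesssim m(t)$ for $s<t$. The weights $\rho^\eta$ with $\eta\ge0$ are excessive. So is $1+Q_\rho*h$ for $0\le h\in L^1(\T^d)$, because $(t-s)^{1/\beta}+s^{1/\beta}\simeq\rho$. By Jensen's inequality, so are its powers with exponent in $(0,1]$. If $m$ is excessive and $\theta>0$, integration in time gives
\begin{equation}\label{duh}
|g|\le\rho^{\theta-\beta}m\quad\Longrightarrow\quad|\partial^kGg|\lesssim\rho^{\theta-|k|}m\qquad(|k|<\beta).
\end{equation}

We write $w\in C^\sigma_\omega$ if the rescaled functions $\omega(z)^{-1}w(t+\rho^\beta\,\cdot\,,x+\rho\,\cdot\,)$ are bounded in $C^\sigma$ on the ball of radius $1/2$ (within their domain), uniformly in $z=(t,x)\in O_T$.

Let $A=\sum_{|k|<\beta}a_k\partial^k$ have smooth coefficients, with $|\partial^la_k|\lesssim\rho^{|k|-\beta-|l|}$ for $|l|\le\gamma$. We use the classical interior parabolic estimates on backward cylinders \cite{Eid}. After rescaling, they say that a solution of $\LL w=Aw+g$ satisfies
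\begin{equation}\label{int}
\|w\|_{C^\sigma_\omega}\lesssim\|w/\omega\|_\infty+\|g\|_{C^{\sigma-\beta}_{\rho^{-\beta}\omega}}
\end{equation}
for non-integer $\sigma\in(\beta,\gamma]$. If $A=0$, any non-integer $\sigma>\beta$ is allowed. For $\sigma<\beta$ the estimate holds with $\|\rho^\beta g/\omega\|_\infty$ as the last term.

\begin{lemma}\label{small}
Let $m$ be excessive, $\theta>0$ and $\omega=\rho^\theta m$. Let $A$ be as above, with $|a_k|\le\eps\rho^{|k|-\beta}$. If $\eps$ is small enough, depending only on the constant in \eqref{duh}, then \textup{(P3)} holds.
\end{lemma}

\begin{proof}
By \eqref{duh}, the operator $GA$ has norm $O(\eps)$ for the norm $\max_{|k|<\beta}\|\rho^{|k|}\partial^kw/\omega\|_\infty$. So $w=G(Aw+g)$ has a unique solution with finite norm. Conversely, any solution of the differential equation with $w/\omega$ bounded has finite norm by \eqref{int}. It solves the integral equation because $|P_{t-s}w(s)|\lesssim s^{\theta/\beta}m(t)\to0$ as $s\to0$.
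\end{proof}

\subsection{Space-time paraproducts}

We use the paraproduct of \cite[Section 2.2]{BM}. Let $\varphi$ be a Schwartz function supported in $\{1/2\le t\le2\}$, with integral one and vanishing moments of orders $0<|k|\le\gamma$. Let $S_i$ be convolution with $2^{i(\beta+d)}\varphi(2^{i\beta}t,2^ix)$, and let $\Delta_i=S_{i+1}-S_i$. We set
\[
\Pp(f,Z)=\sum_{i\ge1}S_{i-1}f\,\Delta_iZ,\qquad\Pt(f,Z)=\Pp(f,Z)+S_0f\,S_1Z .
\]
Then $\Pt(1,Z)=Z$ and $\Pt(f,1)=S_0f$. Both operators are causal. If $f$ vanishes for $t\le0$, then $S_0f=0$ and $\Pt(f,Z)=\Pp(f,Z)$ for $t<1/2$.

\subsection{Regularity structures and solutions}

We use the regularity structure of decorated trees associated with \eqref{spde} \cite{BHZ}. Its polynomial sector is $\Tb$, and $\I$ vanishes on $\Tb$. As in \cite{BM}, non-polynomial trees have non-integer degree. This can be arranged by lowering the degrees of the noises slightly. We take $\gamma$ large, and different from the degree of any tree or monomial.

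We fix a causal kernel $K$ supported in $\{|z|\le1/4\}$. It equals $p$ on $\{|z|\le1/8\}$, is smooth away from the origin, and annihilates polynomials of high enough degree. A \emph{model} is a spatially periodic model $(\Pi,\Gamma)$ that is admissible for $K$. Its bounds are taken on a fixed, large time interval.

We say that models converge \emph{weakly} if they are bounded, $\Gamma^n_{zz'}\to\Gamma_{zz'}$, and $\Pi^n_z\tau\to\Pi_z\tau$ as distributions, for all $z,z',\tau$. Convergence in the model norm implies weak convergence. The time translates of a model converge weakly to it as the translation tends to zero.

The passage from \eqref{spde} to \eqref{red} is the generalised Da Prato--Debussche reduction of \cite[Section 5.5]{BCCH}, which is available under \cite[Assumption 2]{BM}. The trees of degree below $-\beta$ in the right hand side of \eqref{spde} have constant coefficients, and their sum $\Theta^-$ is invariant under the structure group. The right hand side evaluated at $\I\Theta^-+V$ equals $\Theta^-+\bF(V)$, where
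\[
\bF=\sum_{j\in J}\bF_j,\qquad\bF_j(V)=f_j(V,\partial V,\dots)\prod_i\partial^{k_{j,i}}V\;\Theta_j ,
\]
and each $\Theta_j$ is an invariant tree. One sets $u^-=K*\Pi\Theta^-$ and $r=\Pi\Theta^--\LL u^-$. Under weak convergence of models, $r$ converges in $C^\infty$.

If $u$ has positive regularity, \eqref{sub} is the subcriticality condition of \cite{BM}. Otherwise that condition gives \eqref{sub} for every small $\alpha>0$. Note that \eqref{sub} forces $|k_{j,i}|\le\beta-1$.

Let $\V=\Tb+\I\W$ and $\W\supset\Tb$ be the smallest spans of trees such that $\W$ is stable under multiplication by polynomials and contains every product that occurs in $\bF(V)$ for $\V$-valued $V$. Both are sectors. By \eqref{sub} and induction, the degrees in $\W$ exceed $\alpha-\beta$, and the non-polynomial trees in $\V$ have degree above $\alpha$. The coefficient of a tree $\nu$ in $f$ is written $f_\nu$, and the size of the component of degree $\zeta$ is written $|f|_\zeta$.

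\begin{definition}
A \emph{solution} of \eqref{red} on $O_T$ is a $\V$-valued $V\in\D^\gamma_{\rm loc}(O_T)$ such that, with $v=\RR V$,
\begin{equation}\label{sol}
V-\I\bF(V)\in\Tb,\qquad\LL v=r+\RR\bF(V).
\end{equation}
Here $\bF(V)$ is truncated below degree $\gamma-\beta$.
\end{definition}

This is the local form of the usual fixed point problem. It imposes nothing at $t=0$. We quote the following results.

\begin{enumerate}
\item[(F1)] \cite[Theorem 3.10, Lemma 2.12, Proposition 3.28]{Hai14}. For $f\in\D^\sigma_{\rm loc}$ with $\sigma>0$, there is a unique distribution $\RR f$ such that $\RR f-\Pi_zf(z)$ is $O(\lambda^\sigma)$ on test functions localised at $z$ at scale $\lambda$. It depends locally on $f$. On $\V$ one has $\RR f=f_\one$ and $(\Pi_z\tau)(y)=(\Gamma_{yz}\tau)_\one$. The $\Tb$-valued elements of $\D^\sigma$ are the Taylor lifts of $C^\sigma$ functions.
\item[(F2)] \cite[Theorems 4.7, 4.16, Proposition 5.28]{Hai14}. If $f_i\in\D^{\sigma_i}$ take values in sectors with degrees at least $\alpha_i$, where $\alpha_i\le0$, then $f_1f_2\in\D^{\min(\sigma_1+\alpha_2,\sigma_2+\alpha_1)}$. The derivative $\partial^k$ maps $\D^\sigma$ to $\D^{\sigma-|k|}$. Smooth functions act on elements of $\D^\sigma$ with values in a function-like sector. These operations are local and bounded on bounded sets.
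\item[(F3)] \cite[Theorems 5.12, 7.1]{Hai14}. Let $f\in\D^{\gamma-\beta}$ be $\W$-valued on $\{t<T\}$ and supported in a ball of radius at most $1/100$. There is $\mathcal Kf\in\D^\gamma$ on $\{t<T\}$, linear in $f$, such that $\mathcal Kf-\I f\in\Tb$ and $\RR\mathcal Kf=K*\RR f$. It vanishes at times before the support of $f$, and $\|\mathcal Kf\|_{\D^\gamma}\lesssim\|f\|_{\D^{\gamma-\beta}}$ uniformly in $T$.
\item[(F4)] \cite[Sections 3, 5]{BCCH}, \cite{BB}. The first identity in \eqref{sol} implies that $V_{\I\tau}=\Upsilon_F[\tau](\partial_*u)/S(\tau)$. Here $\Upsilon_F[\tau]$ is the elementary differential, $S(\tau)$ is the symmetry factor, and $\partial_*^ku=k!\,V_{X^k}$. For a model built from smooth noises and a preparation map $R$, it also implies that $\RR(\Theta^-+\bF(V))=\sum_\ell\Upsilon_F[R^*\Xi_\ell](u,\partial u,\dots)\,\xi_\ell$.
\end{enumerate}

\subsection{Weighted modelled distributions}

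For a weight $\omega$ on $O_T$, let $\D^\sigma_\omega$ be the space with norm
\begin{equation}\label{norm}
\|f\|_{\sigma,\omega}=\sup_{z,\ \zeta<\sigma}\frac{\rho(z)^\zeta|f(z)|_\zeta}{\omega(z)}+\sup_{\substack{|z-z'|\le\rho(z)/2\\ \zeta<\sigma}}\frac{\rho(z)^\sigma\,|f(z')-\Gamma_{z'z}f(z)|_\zeta}{\omega(z)\,|z-z'|^{\sigma-\zeta}} .
\end{equation}
For powers of $\rho$, such spaces appear in \cite{CCHS}. The $\Tb$-valued elements of $\D^\sigma_\omega$ are the Taylor lifts of functions in $C^\sigma_\omega$.

Fix $z$, dilate space-time around $z$ by $\lambda=\rho(z)$, and multiply each tree $\tau$ by $\lambda^{|\tau|}$. This respects products and preserves the bounds on $\Gamma$. It turns \eqref{norm} near $z$ into $\omega(z)^{-1}$ times an unweighted norm. Hence (F2) gives the following \emph{weight rules}, with constants independent of $T$:
\begin{itemize}
\item weights multiply under products, and $\partial^k$ multiplies the weight by $\rho^{-|k|}$;
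\item smooth functions act on function-like elements of weight $1$, boundedly on bounded sets;
\item an invariant tree $\Theta$ has weight $\rho^{|\Theta|}$, and truncation preserves the weight.
\end{itemize}
We denote by $\UU$ the space of $\V$-valued elements of $\D^\gamma_\omega$, and by $\FF$ the space of $\W$-valued elements of $\D^{\gamma-\beta}_{\rho^{-\beta}\omega}$.

\section{The paracontrolled ansatz}\label{sec:ansatz}

This section is a weighted and causal version of the representation theorem of Bailleul and Hoshino \cite{BH}. Only positive degrees occur, which allows a short pointwise proof.

We call $f$ \emph{$\sigma$-flat at $z$} if $|f(y)|\lesssim|y-z|^\sigma(1+|y-z|)^{N_0}$, where $N_0$ is a fixed large number. We call $f$ \emph{$\sigma$-regular at $z$} if $|f(y)-q(y-z)|\lesssim|y-z|^\sigma$ for $|y-z|\le1$, for some polynomial $q$ of degree below $\sigma$ with bounded coefficients. For non-integer $\sigma$, the space $C^\sigma$ consists of the functions that are $\sigma$-regular at every point, uniformly.

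\begin{lemma}\label{flat}
Let $Z\in C^\zeta$ with $0<\zeta<\gamma$, or let $Z=1$ and $\zeta=0$. Let $\sigma>0$ and suppose $\mu=\sigma+\zeta\notin\N$. If $f$ is $\sigma$-flat at $z$, then $\Pt(f,Z)$ is $\mu$-regular at $z$, with a constant linear in that of $f$.
\end{lemma}

\begin{proof}
The term $S_0f\,S_1Z$ is smooth, and it is the only term if $Z=1$. Put $h=|y-z|\le1$ and $B_i=S_{i-1}f\,\Delta_iZ$. Since the kernel of $\Delta_i$ has vanishing moments,
\[
|\partial^kB_i(y)|\lesssim2^{i(|k|-\zeta)}(2^{-i}+h)^\sigma .
\]
Let $q_i$ be the Taylor polynomial of $B_i$ at $z$ of degree below $\mu$. Its coefficients are $O(2^{i(|k|-\mu)})$, so $\sum_iq_i$ converges. If $2^{-i}\ge h$, Taylor's formula gives
\[
|B_i-q_i|(y)\lesssim\sum_{\mu<|k|<\mu+\beta}h^{|k|}2^{i(|k|-\mu)} .
\]
If $2^{-i}<h$, then $|B_i|+|q_i|\lesssim2^{-i\zeta}h^\sigma+\sum_{|k|<\mu}h^{|k|}2^{i(|k|-\mu)}$ at $y$. Both bounds sum over $i$ to $O(h^\mu)$.
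\end{proof}

For the trees $\tau\in\V$ of degree below $\gamma$, define $Z_\tau$ recursively by
\begin{equation}\label{defZ}
\Pi_z\tau=\sum_\nu\Pt\big((\Gamma_{\cdot\,z}\tau)_\nu,\,Z_\nu\big).
\end{equation}
The term $\nu=\tau$ equals $Z_\tau$, and all other terms have $|\nu|<|\tau|$. This is the recursion of \cite{BH}. The data of \cite{BM} come from the same recursion, up to smooth terms, with the monomials moved into the paraproducts. We do not use this fact.

\begin{lemma}\label{data}
The function $Z_\tau$ does not depend on $z$, and it is spatially periodic. One has $Z_\one=1$, $Z_{X^k}=0$ for $k\ne0$, and $Z_\tau\in C^{|\tau|}$ for non-polynomial $\tau$. If the models converge weakly, then $Z_\tau$ converges locally uniformly.
\end{lemma}

\begin{proof}
We argue by induction on $|\tau|$. Suppose that \eqref{defZ} holds at $z$ for $\tau$ and for all lower trees. Since $\Pi_{z'}=\Pi_z\Gamma_{zz'}$ and $\Gamma_{\cdot\,z'}=\Gamma_{\cdot\,z}\Gamma_{zz'}$, it then holds at $z'$ by linearity. This proves independence of $z$, and periodicity follows. The values on monomials follow from $S_0q=q$ for polynomials $q$ of degree below $\gamma$.

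The function $\Pi_z\tau$ is $|\tau|$-flat at $z$, and $(\Gamma_{\cdot\,z}\tau)_\nu$ is $(|\tau|-|\nu|)$-flat at $z$. Polynomial growth at large distances holds because the $\Gamma$'s are unipotent and bounded at distance one. By Lemma~\ref{flat}, $Z_\tau$ is $|\tau|$-regular at every $z$. The last claim follows from dominated convergence and the uniform H\"older bounds.
\end{proof}

\begin{proposition}\label{para}
Let $\omega\lesssim\rho^\mu$ with $\mu<\gamma$. Let $W\in\UU$ and $0<s<T/2$. Then
\[
\Big\|\RR W-\sum_{\nu\notin\Tb}\Pp\big(1_{t>s/2}W_\nu,Z_\nu\big)\Big\|_{C^\gamma([s,T)\times\T^d)}\lesssim s^{(\mu-\gamma)/\beta}\|W\|_\UU .
\]
\end{proposition}

\begin{proof}
Assume $\|W\|_\UU=1$. Fix $z\in[s,T)\times\T^d$ and put $f=1_{t>s/2}W-\Gamma_{\cdot\,z}W(z)$ on $\{t<T\}$.

Each $f_\nu$ is $(\gamma-|\nu|)$-flat at $z$, with constant $O(s^{(\mu-\gamma)/\beta})$. For $|y-z|\le\rho(z)/2$, this is the second part of \eqref{norm}. For larger $|y-z|$, bound the two terms of $f$ separately by the first part of \eqref{norm}, using $\rho(z)+\rho(y)\lesssim|y-z|$.

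On $[s,T)\times\T^d$, by (F1), \eqref{defZ} and Lemma~\ref{data}, the function to be estimated equals
\[
f_\one-\sum_\nu\Pt(f_\nu,Z_\nu).
\]
By Lemma~\ref{flat}, it is $\gamma$-regular at $z$ with the stated constant. By causality, no value at a time $t\ge T$ is used.
\end{proof}

\section{The linearised equation}\label{sec:lin}

In this section $\bar u$ is a stable profile, $\bar U=\jj\bar u$ and $T\le T_0$. Implicit constants depend on $M$ and on the model, but not on $T$. We write $e_j=e_j(\eta)$ and $\bF_0=\sum_{j\in J_0}\bF_j$.

\subsection{Bounds on the nonlinearity}

\begin{lemma}\label{nonlin}
Suppose that $\bF_j$ is not a constant multiple of $\Theta_j$. Let $V=\bar U+W$ with $\|W\|_\UU\le R$. For $n=0,1,2$,
\[
\big\|D^n\bF_j(V)(W_1,\dots,W_n)\big\|_{\gamma-\beta,\ \rho^{e_j-\beta+n\theta}m}\lesssim_R\prod_{i=1}^n\|W_i\|_\UU .
\]
\end{lemma}

\begin{proof}
The factor $\partial^kV$ has order $\gamma-|k|$, and its degrees are at least $-(|k|-\alpha)_+$. The arguments of $f_j$ are function-like and have order above $\gamma-\alpha$. By (F2), each product that we consider has order at least
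\[
\gamma-\alpha+|\Theta_j|-\sum_i(|k_{j,i}|-\alpha)_+=\gamma-\beta+e_j(\alpha)>\gamma-\beta .
\]

By (P1) and (P2), $\partial^kV$ has weight $b_k$ and $\partial^kW_i$ has weight $\rho^\theta b_k$. Since $\eta\ge\mathsf m$, the arguments of $f_j$ have weight $1$. The weight rules then give $D^n\bF_j(V)(W_1,\dots,W_n)$ the weight
\[
\rho^{n\theta+|\Theta_j|}\prod_ib_{k_{j,i}} .
\]
Suppose that some $|k_{j,i}|$ exceeds $\eta$. Keep one factor $m$ and bound the others by $M\rho^\eta$. This gives $O(\rho^{n\theta+e_j-\beta}m)$. Otherwise $\eta\ge0$ and $m=\rho^\eta$, and the weight equals $\rho^{n\theta+e_j-\beta}m$.
\end{proof}

In particular, $\A=D\bF_0(\bar U)$ is bounded from $\UU$ to $\FF$. It is a sum of derivatives $\partial^k$ with $|k|\le\beta-1$, multiplied by $\Tb$-valued coefficients. It acts on Taylor lifts as $A$ acts on functions. The same power counting shows that $A$ satisfies the hypothesis of \eqref{int}.

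\subsection{A local parametrix}

\begin{lemma}\label{param}
There are bounded linear maps $\G:\FF\to\UU$ and $E:\FF\to C^{\gamma-\beta}_{\rho^{-\beta}\omega}$ such that
\[
\G f-\I f\in\Tb,\qquad\LL\RR\G f=\RR f+Ef .
\]
\end{lemma}

\begin{proof}
Cover $O_T$ by balls $B_a$ with centres $z_a\in O_T$ and radii $\lambda_a=\rho(z_a)/100$, such that the balls $5B_a$ have bounded overlap. Choose a partition of unity $\psi_a\in C_c^\infty(B_a)$ on $O_T$. Choose $\chi_a\in C_c^\infty(3B_a)$ equal to one on $2B_a$. We may assume that the derivatives of order $k$ of $\psi_a$ and $\chi_a$ are $O(\lambda_a^{-|k|})$. Put $\omega_a=\omega(z_a)$ and assume $\|f\|_\FF=1$. All statements below refer to $t<T$.

Let $f_a=(\jj\psi_a)f$. By the weight rules, its unweighted $\D^{\gamma-\beta}$ norm is $O(\omega_a\lambda_a^{-\gamma})$. For pairs of points at distance greater than $\lambda_a$, this uses the bound $|f_a|_\zeta\lesssim\omega_a\lambda_a^{-\beta-\zeta}$. By (F3), $H_a=\mathcal Kf_a$ has $\D^\gamma$ norm $O(\omega_a\lambda_a^{-\gamma})$.

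Every $z\in5B_a$ lies within $O(\lambda_a)$ of a point $z'$ that precedes $B_a$ in time. There $H_a(z')=0$, so
\[
|H_a(z)|_\zeta=|H_a(z)-\Gamma_{zz'}H_a(z')|_\zeta\lesssim\omega_a\lambda_a^{-\zeta}.
\]
In particular $h_a=\RR H_a=K*\RR f_a$ is $O(\omega_a)$ on $5B_a$.

Since $K=p$ near the origin, $\LL h_a=\RR f_a$ on $5B_a$. The right hand side vanishes outside $B_a$. The interior estimates therefore give
\begin{equation}\label{ann}
|\partial^kh_a|\lesssim_k\omega_a\lambda_a^{-|k|}\qquad\text{on }4B_a\setminus2B_a .
\end{equation}
Outside $B_a$, the function $H_a$ is $\Tb$-valued, so it equals $\jj h_a$. Define
\[
\G_af=H_a-\jj\big((1-\chi_a)h_a\big).
\]
This is supported in $3B_a$. By the bounds on $H_a$ and \eqref{ann}, it has norm $O(1)$ in $\UU$. Moreover $\G_af-\I f_a\in\Tb$, and
\[
\LL\RR\G_af=\LL(\chi_ah_a)=\RR f_a+[\LL,\chi_a]h_a .
\]
The commutator is supported in $3B_a\setminus2B_a$. By \eqref{ann}, its derivatives of order $k$ are $O(\omega_a\lambda_a^{-\beta-|k|})$. It remains to sum over $a$, using bounded overlap and $\sum_af_a=f$.
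\end{proof}

\subsection{Reduction to the classical problem}

\begin{proposition}\label{linear}
For every $f\in\FF$ there is exactly one $W=\mathcal Sf\in\UU$ such that
\begin{equation}\label{lineq}
W-\I(\A W+f)\in\Tb,\qquad\LL\RR W=\RR(\A W+f).
\end{equation}
The linear map $\mathcal S:\FF\to\UU$ is bounded uniformly in $T$.
\end{proposition}

\begin{proof}
The operator $\A$ preserves $\Tb$ and lowers degrees by at most $\beta-1$. Hence $\I\A$ vanishes on $\Tb$ and raises the degree of every other tree by at least one.

Set $W_1=\G f$ and $W_{i+1}=\G\A W_i$. The non-polynomial part of $W_i$ has degree above $\alpha+i-1$. So $W_n$ is $\Tb$-valued for a fixed $n\ge\gamma+1$, and so is $\A W_n$. Let $W'=W_1+\dots+W_n$. By Lemma~\ref{param},
\[
W'-\I(\A W'+f)\in\Tb,\qquad\LL\RR W'=\RR(\A W'+f)-g,
\]
where
\[
g=\RR\A W_n-E\Big(f+\sum_{i<n}\A W_i\Big).
\]
Since $\A W_n$ is $\Tb$-valued, $g$ is a classical function in $C^{\gamma-\beta}_{\rho^{-\beta}\omega}$, with norm $O(\|f\|_\FF)$. By (P3) and \eqref{int}, there is $w\in C^\gamma_\omega$ with $\LL w=Aw+g$ and with norm $O(\|f\|_\FF)$. Then $W=W'+\jj w$ solves \eqref{lineq}.

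For uniqueness, let $W$ solve \eqref{lineq} with $f=0$. At any point, a non-polynomial tree of minimal degree in $W$ cannot occur in $\I\A W$. So there is no such tree, and $W=\jj w$. Then $\LL w=Aw$ and $w/\omega$ is bounded. By (P3), $w=0$.
\end{proof}

\section{A fixed point argument}\label{sec:fix}

We first record how a solution behaves when it is restarted at a positive time.

\begin{lemma}\label{restart}
Let $V$ be a solution on $O_T$ and let $0<s<T$. Then $v(s)\in C^\alpha$, and $V(s+\cdot)-\jj(P_\cdot v(s))$ belongs to $\D^\gamma_{\rho^\alpha}$ near $t=0$.
\end{lemma}

\begin{proof}
The truncation of $V$ below degree $\alpha$ is $\Tb$-valued. So $v$ is $C^\alpha$ in space-time near time $s$, and $k!\,V_{X^k}=\partial^kv$ for $|k|<\alpha$. For such $k$, both $\partial^kv(s+t)$ and $\partial^kP_tv(s)$ differ from $\partial^kv(s)$ by $O(\rho^{\alpha-|k|})$. This bounds the components of degree below $\alpha$. The other components and the increments are bounded for each term separately. Indeed, $V$ is bounded in $\D^\gamma$ near time $s$, and $|\partial^kP_tv(s)|\lesssim\rho^{\alpha-|k|}$ for $|k|>\alpha$.
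\end{proof}

\begin{proof}[Proof of Theorem~\ref{transfer}]
\emph{Existence.} Write $V=\bar U+W$ and set
\[
\NN(W)=\jj r+\sum_{j\notin J_0}\bF_j(\bar U+W)+\big(\bF_0(\bar U+W)-\bF_0(\bar U)-\A W\big).
\]
The term $\bF_0(\bar U)$ is the Taylor lift of $\LL\bar u$. Hence, for $W\in\UU$, equation \eqref{sol} is equivalent to $W=\mathcal S\NN(W)$.

We claim that there is $c>0$ such that, for $W,W'$ in the ball of radius $R$ in $\UU$,
\begin{equation}\label{contr}
\|\NN(0)\|_\FF\lesssim T^c,\qquad\|\NN(W)-\NN(W')\|_\FF\lesssim_RT^c\|W-W'\|_\UU .
\end{equation}
There are three kinds of terms.
\begin{itemize}
\item By (P1), $\rho^\alpha\lesssim\omega$. So $\jj r$ has weight $1\lesssim\rho^{\beta-\alpha}\rho^{-\beta}\omega$. A constant multiple of $\Theta_j$ has weight $\rho^{|\Theta_j|}\lesssim\rho^{e_j(\alpha)}\rho^{-\beta}\omega$.
\item For the other $j\notin J_0$, Lemma~\ref{nonlin} gives $\bF_j(\bar U)$ the weight $\rho^{e_j-\theta}\rho^{-\beta}\omega$. It gives $D\bF_j(V)W_1$ the weight $\rho^{e_j}\rho^{-\beta}\omega$.
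\item The last bracket vanishes at $W=0$. Its derivative in the direction $W_1$ is $\int_0^1D^2\bF_0(\bar U+\kappa W)(W,W_1)\,d\kappa$, which has weight $\rho^\theta\rho^{-\beta}\omega$.
\end{itemize}
This proves \eqref{contr}. By Proposition~\ref{linear}, $\mathcal S\NN$ is a contraction of the unit ball of $\UU$ for small $T$.

\emph{Uniqueness.} By \eqref{contr} with $R$ large, two solutions as in (i) agree for small times. To propagate this, suppose that two solutions agree on $(0,s)$ and are both defined beyond $s$. They have the same value $v(s)$.

Choose $\eta'<\alpha$ close to $\alpha$, so that $\eta'$ is positive and admissible with no critical terms. For this exponent and small $\theta$, the function $P_\cdot v(s)$ is a stable profile with weight $\rho^{\eta'}$, by Lemma~\ref{small} with $A=0$. By Lemma~\ref{restart}, both restarted solutions lie in its uniqueness class for the translated model. So they agree beyond $s$. This proves (i).

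\emph{Continuity.} The functions $W^n=V^n-\jj\bar u^n$ have norm at most one, with weights $\rho^\theta m^n$ that are locally bounded uniformly in $n$. Thus they are locally bounded and equicontinuous. Let $W$ be a locally uniform limit of a subsequence. Passing to the limit in \eqref{norm} shows that $W\in\UU$. By (P2), $\jj\bar u^n\to\bar U$. So $V'=\bar U+W$ is the limit of $V^n$ along the subsequence, and it satisfies the first identity in \eqref{sol}.

The distributions $\RR^n\bF(V^n)=\LL v^n-r^n$ converge to $\LL v'-r$. They satisfy the bound in (F1) with uniform constants, and $\Pi^n_z\bF(V^n)(z)\to\Pi_z\bF(V')(z)$. By the uniqueness in (F1), $\LL v'-r=\RR\bF(V')$. So $V'$ is a solution, and $V'=V$ by (i). This proves (ii).

\emph{The ansatz.} By (P1), $\omega\lesssim\rho^{\eta+\theta}$ and $\eta+\theta\le\alpha<\gamma$. The non-polynomial coefficients of $W$ are those of $V$, which are the $u_\tau$ by (F4). Part (iii) is therefore Proposition~\ref{para} with $\mu=\eta+\theta$.
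\end{proof}

\section{Critical initial data}\label{sec:crit}

We now solve the classical equation $\LL\bar u=F_0(\bar u)$. Every critical term has at least two factors $\partial^kv$ with $|k|>\eta$. Indeed, with no such factor one has $e_j=\beta-\eta>0$, and with exactly one, $e_j=\beta-|k|>0$. Moreover, the orders of these $n\ge2$ factors add up to $\beta+(n-1)\eta$.

\subsection{Carleson estimates}

The case $\eta=0$ needs a square function estimate. For periodic functions on $(0,T)\times\R^d$, set
\[
\mathcal C(g)=\sup_{x,\ \lambda^\beta\le T}\lambda^{-d}\int_0^{\lambda^\beta}\!\!\int_{B(x,\lambda)}|g|\,\frac{dy\,dt}t,\qquad\|g\|_Y=\|tg\|_\infty+\mathcal C(tg),
\]
\[
[u]=\max_{0<|k|<\beta}\Big(\|\rho^{|k|}\partial^ku\|_\infty+\mathcal C\big(|\rho^{|k|}\partial^ku|^2\big)^{1/2}\Big).
\]

\begin{lemma}\label{carl}
Uniformly in $T$, one has $[P_\cdot u_0]\lesssim\|u_0\|_\infty$ and $\|Gg\|_\infty+[Gg]\lesssim\|g\|_Y$. If $u_0$ is continuous, then $[P_\cdot u_0]\to0$ as $T\to0$.
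\end{lemma}

\begin{proof}
The supremum bounds for $P_tu_0$ follow from the kernel bound. For the Carleson bound on $B(x,\lambda)$, split $u_0$ into its parts inside and outside $B(x,2\lambda)$. The inner part is handled by Plancherel's theorem, since $\int_0^\infty(\rho|\xi|)^{2|k|}e^{-2ta(\xi)}\,dt/t\lesssim1$. The outer part contributes $O(\|u_0\|_\infty\,\rho/\lambda)$ to $\rho^{|k|}\partial^kP_tu_0$, which is enough. For smooth $u_0$ one has $[P_\cdot u_0]\lesssim T^{1/\beta}$. The last claim follows by density.

Now let $\|g\|_Y=1$, and split the time integral in $Gg$ at $t/2$. On $(t/2,t)$ use $|g(s)|\le1/s$. On $(0,t/2)$ the kernel of $\partial^kP_{t-s}$ is $O(\rho^{-|k|}Q_\rho)$. Cover $\R^d$ by balls of radius $\rho$ and use $\mathcal C(tg)\le1$ on each of them. This gives $\rho^{|k|}|\partial^kGg|\lesssim1$ for $|k|<\beta$.

By the tail of $Q$, the same argument shows that the part of $g$ outside $B(x,2\lambda)$ contributes $O(\rho/\lambda)$ on $(0,\lambda^\beta)\times B(x,\lambda)$. It remains to treat $w=Gg'$ on $(0,\infty)\times\R^d$, where $g'$ is the restriction of $g$ to $(0,\lambda^\beta)\times B(x,2\lambda)$. We may assume that $g'$ vanishes for small $t$; the general case follows by Fatou's lemma. We have $\iint|g'|\lesssim\lambda^d$ and $\iint t|g'|^2\lesssim\lambda^d$. Since $|w|\lesssim1$ on the support of $g'$, the energy identity gives
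\[
\iint a(\xi)|\hat w|^2\,d\xi\,dt\lesssim\iint|w|\,|g'|\lesssim\lambda^d .
\]

We claim that if $\dot y+ay=h$ on $(0,\infty)$, with $y(0)=0$, $a>0$ and $0<\sigma<1$, then
\begin{equation}\label{ode}
\int_0^\infty(at)^{2\sigma}|y|^2\,\frac{dt}t\lesssim\int_0^\infty a|y|^2\,dt+\int_0^\infty t|h|^2\,dt .
\end{equation}
By scaling we may take $a=1$. Call the right hand side $I$. From $(t|y|^2)'+t|y|^2\le|y|^2+t|h|^2$ we get $|y(1)|^2+\int t|y|^2\lesssim I$. This controls the integral over $t\ge1$. For $t\le1$, the Cauchy--Schwarz inequality gives
\[
|y(t)|\le|y(1)|+\int_t^1(|y|+|h|)\lesssim I^{1/2}\big(1+\log(1/t)\big)^{1/2},
\]
which controls the rest.

Apply \eqref{ode} to $y=\hat w(\cdot,\xi)$ with $\sigma=|k|/\beta$, and integrate in $\xi$. This gives $\iint|\rho^{|k|}\partial^kw|^2\,dy\,dt/t\lesssim\lambda^d$, as required.
\end{proof}

\subsection{Construction of the profiles}

Fix $\eta$ as in Theorem~\ref{main}, and fix $\theta>0$ smaller than $\alpha-\eta_+$ and than $\min_{j\notin J_0}e_j(\eta)$.

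\begin{proposition}\label{det}
For $u_0\in\E^\eta$ there are $T_0$ and $M$ with the following property. Every sequence $u_0^n\to u_0$ in $\E^\eta$ has a subsequence along which:
\begin{enumerate}
\item[(a)] There are stable profiles $\bar u,\bar u^n\in C([0,T_0);\E^\eta)$ with initial values $u_0,u_0^n$, with constant $M$ and with a common weight $m$. If $\eta<0$, then $m(t)$ is bounded in $\E^\eta$.
\item[(b)] $\bar u^n\to\bar u$ in $\E^\eta$, uniformly in time, and hence locally uniformly on $O_{T_0}$.
\item[(c)] If $u_0^n\in C^\alpha$, then $\bar u^n-P_\cdot u_0^n\in C^\gamma_{\rho^\alpha}$ near $t=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: weights and norms.} Let $\delta>0$ be small. Pass to a subsequence, indexed by $n\ge1$, with $\|u_0^n-u_0\|_{\E^\eta}\le\delta4^{-n}$. If $\eta\ge0$, put $m=\rho^\eta$. If $\eta<0$, put $p=d/|\eta|$, $q=\min(p,2)$ and
\[
h=|u_0|+\sum_n2^n|u_0^n-u_0|,\qquad m=\big(1+Q_\rho*h^q\big)^{1/q}.
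\]
Then $m$ and $m^q$ are excessive, $m(t)$ is bounded in $L^p$, and $1\le m\lesssim\rho^\eta$ by H\"older's inequality. In all cases (P1) holds, and $|\partial^kP_tu_0|\lesssim b_k$ for all $k$. The same is true for $u_0^n$.

Define
\[
\eps=\begin{cases}\max_{\eta<|k|<\beta}\|\rho^{|k|-\eta}\partial^kP_tu_0\|_\infty,&\eta>0,\\ [P_\cdot u_0],&\eta=0,\\ \|\rho^{-\eta}m\|_\infty,&\eta<0,\end{cases}
\]
with norms taken on $O_T$. By density of smooth functions, $\eps\to0$ as $T\to0$. Moreover, we can choose $T_0$, depending only on $u_0$ and $\delta$, such that $\eps\lesssim\delta$ on $O_{T_0}$ for $u_0$ and for all $u_0^n$. Let
\[
\|w\|_*=\max_{|k|<\beta}\|\rho^{|k|}\partial^kw/m\|_\infty\quad(\eta\ne0),\qquad\|w\|_*=\|w\|_\infty+[w]\quad(\eta=0).
\]

\emph{Step 2: contraction.} We seek $\bar u=P_\cdot u_0+w$, where $w$ is a fixed point of $\Phi(w)=GF_0(P_\cdot u_0+w)$. If $J_0=\emptyset$, then $w=0$. Otherwise we claim that $\|\Phi(0)\|_*\lesssim\eps^2$ for $\eta\ge0$, that $\|\Phi(0)\|_*\lesssim\eps$ for $\eta<0$, and that $\Phi$ has Lipschitz constant $O(\eps+\delta')$ on the ball of radius $\delta'\le1$.

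For $\eta>0$, the factors with $|k|\le\eta$ are bounded. The others, of which there are at least two, are $O((\eps+\delta')\rho^{\eta-|k|})$. So $F_0$ is $O((\eps+\delta')^2\rho^{\eta-\beta})$, and we apply \eqref{duh} with weight $1$ and exponent $\eta$.

For $\eta=0$, bound all but two of the factors $\rho^{|k|}\partial^k(P_\cdot u_0+w)$ with $k\ne0$ in the supremum norm, and apply the Cauchy--Schwarz inequality. This gives $\|F_0\|_Y\lesssim(\eps+\delta')^2$, and we apply Lemma~\ref{carl}.

For $\eta<0$, we have $q>1$, because $J_0\ne\emptyset$. A critical term with $n\ge2$ factors is bounded by a constant times
\[
\rho^{-\beta}(\rho^{-\eta}m)^{n-1}m\le\eps^{n-q}\rho^{|\eta|(q-1)-\beta}m^q .
\]
By \eqref{duh} with the weight $m^q$, its image under $\partial^kG$ is bounded by a constant times
\[
\eps^{n-q}\rho^{|\eta|(q-1)-|k|}m^q\le\eps^{n-1}\rho^{-|k|}m .
\]

In each case, differences are estimated in the same way, one factor at a time. This proves the claim. Fix $\delta'$ small, and then $\delta$ small. We obtain fixed points $w$ and $w^n$, with $\|w\|_*\lesssim\eps$ on every $O_T$ with $T\le T_0$. The same estimates give $\|w^n-w\|_*\lesssim2^{-n}$. For $\eta<0$, this uses $|u_0^n-u_0|\le2^{-n}h$.

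We also have $\sup_t\|w(t)\|_{\E^\eta}\lesssim\|w\|_*$. This is clear for $\eta\le0$. For $\eta>0$ it follows by interpolation, since $J_0\ne\emptyset$ implies $\eta<\beta-1$. This gives (b). Together with $\eps\to0$, it also gives continuity at $t=0$.

\emph{Step 3: stability.} We have $\LL w=F_0(\bar u)=O(\rho^{-\beta}m)$. By \eqref{int} with $A=0$, $w\in C^\sigma_m$ for all $\sigma<\beta$. If $w\in C^\sigma_m$ for a non-integer $\sigma>\beta-1$, then $F_0(\bar u)\in C^{\sigma-\beta+1}_{\rho^{-\beta}m}$, and so $w\in C^{\sigma+1}_m$. Iterating gives (P2).

When a critical term is differentiated, at least one factor with $|k|>\eta$ remains. So the coefficients of $A$ satisfy $|a_k|\lesssim\eps\rho^{|k|-\beta}$. Lemma~\ref{small} gives (P3) if $\delta$ is small. The same applies to $\bar u^n$, and (a) is proved.

\emph{Step 4: H\"older data.} Let $u_0^n\in C^\alpha$, and use the norm $\max_{|k|<\beta}\|\rho^{|k|-\alpha}\partial^kw\|_\infty$. On its unit ball, the $j$-th term and its Lipschitz constant are $O(\rho^{e_j(\alpha)+\alpha-\beta})$. By \eqref{sub} and \eqref{duh}, the map $\Phi$ is a contraction of this ball for small $T$. Its fixed point has $\|\cdot\|_*$ norm $O(T^{(\alpha-\eta_+)/\beta})$. So it equals $w^n$ for small $T$. The iteration of Step 3, with $\rho^\alpha$ in place of $m$, gives (c).
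\end{proof}

For $\eta<0$, the weight depends on the sequence through $h$. It always dominates the weight built from $h=|u_0|$. By uniqueness in Step 2 and by Theorem~\ref{transfer}(i), neither $\bar u$ nor the solution attached to it depends on the sequence.

\subsection{Proof of Theorem~\ref{main}}

Let $V=\jj\bar u+W$ be given by Proposition~\ref{det} and Theorem~\ref{transfer}. We have
\begin{equation}\label{decay}
\|\RR W(t)\|_{\E^\eta}\lesssim t^{\theta/\beta}.
\end{equation}
For $\eta\le0$, this follows from $|\RR W|\le\rho^\theta m$. For $\eta>0$, it follows from $\RR W\in C^\alpha_{\rho^{\eta+\theta}}$, which is obtained by truncating $W$ below degree $\alpha$. Hence $v(t)\to u_0$ in $\E^\eta$. Part (ii) is Theorem~\ref{transfer}(iii), and part (iv) follows from (F4) and \eqref{sol}.

We next prove uniqueness. Let $V'$ be any solution with $v'(t)\to u_0$ in $\E^\eta$. Take $s_n\to0$, and apply Proposition~\ref{det} to $u_0^n=v'(s_n)\in C^\alpha$. By Lemma~\ref{restart} and part (c) of that proposition,
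\[
V'(s_n+\cdot)-\jj\bar u^n\in\D^\gamma_{\rho^\alpha}\subset\D^\gamma_\omega
\]
near $t=0$. By Theorem~\ref{transfer}(i), $V'(s_n+\cdot)$ is the solution attached to $\bar u^n$ and to the model translated by $s_n$. These models converge weakly. So Theorem~\ref{transfer}(ii) gives $V'(s_n+\cdot)\to V$, and hence $V'=V$.

It suffices to prove (iii) along a subsequence of any given subsequence. Proposition~\ref{det} and Theorem~\ref{transfer}(ii) give a common existence time and locally uniform convergence of $V^n$. On $[s,T']$, the functions $\RR^nW^n$ are bounded in $C^\alpha$, so they converge in $C([s,T'];\E^\eta)$. Near $t=0$ they are uniformly small by \eqref{decay}. Together with (b), this gives convergence in $C([0,T'];\E^\eta)$.

Finally, the remainders $u_s^\#$ are bounded in $C^\gamma$ by Theorem~\ref{transfer}(iii) and (P2). They converge uniformly by Lemma~\ref{data} and the convergence of the coefficients. So they converge in $C^{\gamma'}$. \qed

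\section{Large profiles and non-uniqueness}\label{sec:ex}

The profiles of Section~\ref{sec:crit} are small at small scales. We now apply Theorem~\ref{transfer} to profiles that are not.

\begin{proof}[Proof of Theorem~\ref{nonunique}]
The deterministic mechanism is the classical one of two different lifts of a circle-valued map. The exponent $\eta=0$ is admissible for \eqref{cex}, with $F_0(u)=-g(u)(\partial_xu)^2$. Take $m=1$ and $\theta$ small. Let $\chi$ be the indicator function of $[0,1/2)\subset\T$, and set
\[
\bar u^\pm=\exp(\pm i\pi P_t\chi).
\]
These functions have modulus one, solve $\LL\bar u=F_0(\bar u)$, and satisfy (P2). Both converge to $u_0=1-2\chi$ in every $L^p$ with $p<\infty$.

Near the unit circle one has $\LL\log u=u^{-1}(\LL u-F_0(u))$ for any local branch of the logarithm. Linearising at $\bar u^\pm$ gives
\[
\LL(w/\bar u^\pm)=(\LL w-Aw)/\bar u^\pm .
\]
So (P3) reduces to Lemma~\ref{small} with $A=0$. Theorem~\ref{transfer} gives solutions $u^\pm$ with $|u^\pm-\bar u^\pm|\le t^{\theta/2}$. By symmetry $P_t\chi(0)=1/2$. Hence $u^\pm(t,0)\to\pm i$, and the two solutions are distinct.

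The shifted profiles $\bar u^\pm(\cdot+1/n)$ are stable, with the same constants. The solutions attached to them converge uniformly, as $t\to0$, to the smooth data $\exp(\pm i\pi P_{1/n}\chi)$. They are therefore the unique solutions with these data given by Theorem~\ref{main}. By Theorem~\ref{transfer}(ii), they converge to $u^\pm$.
\end{proof}

\begin{example}[Bounded data for a scalar equation]
Let $N=1$, $L=\Delta$, $\eta=0$ and $F_0=h(u)|\nabla u|^2$. Let $H$ be an increasing solution of $H''=hH'$. For $u_0\in L^\infty$, the function $\bar u=H^{-1}(P_tH(u_0))$ solves $\LL\bar u=F_0(\bar u)$, and $\LL(H'(\bar u)w)=H'(\bar u)(\LL w-Aw)$. So $\bar u$ is a stable profile with $m=1$. This recovers local existence for bounded data, which is the setting of \cite{SS}.
\end{example}

\begin{example}[The $\Phi^4$ equation started from infinity]
Take the $\Phi^4$ equation of the introduction, with any $\delta$, with $\eta=-1$ and with $\theta$ small. For $2\le n\le\infty$, set $\bar u^n=m^n=(2t+n^{-2})^{-1/2}$ on $O_{1/4}$. Conditions (P1) and (P2) hold uniformly in $n$.

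Here $A=-3(\bar u^n)^2$, so the linearised equation reads $\LL((\bar u^n)^{-3}w)=(\bar u^n)^{-3}g$. Since $(\bar u^n)^{-2}$ increases in time, (P3) holds with constant $2/\theta$. By Theorem~\ref{transfer}, the solutions with constant data $v(0)=n$ exist on a common interval. As $n\to\infty$ they converge to a solution that has the expansion \eqref{ansatz} and satisfies
\[
v(t,x)=(2t)^{-1/2}\big(1+O(t^{\theta/2})\big).
\]
\end{example}

\end{document}
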